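\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\tG}{\widetilde{G}}
\DeclareMathOperator{\CHM}{CHM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lef}{Lef}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}

\begin{document}
\title{Motives of quaternionic modular forms over totally real fields}
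\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B$ be a quaternion algebra, not totally definite, over a totally real field $F$. We construct Hecke equivariant Chow motives over the reflex field for modular forms on $B$ of every paritious cohomological weight. They give one copy of the forms in even weight, and two copies, one of them quadratically twisted, in odd weight. We deduce that every Hilbert newform of such a weight has a rank two Grothendieck motive over $F$ itself, with the possible exception of the forms of parallel weight $2$ or $3$ which occur on no Shimura curve.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Sc} Scholl attaches a Chow motive to a space of elliptic cusp forms, and a Grothendieck motive of rank two to each newform. Iovita and Spie\ss{} \cite{IS} constructed the analogous Chow motive, in even weight, for an indefinite division quaternion algebra over $\Q$. Masdeu and Seveso \cite{MS} reached all weights by means of Dirac operators; in odd weight their motive gives two copies of the forms. Ancona \cite{An} lifts all the automorphic local systems on a Shimura variety of PEL type to relative Chow motives, and the functoriality of his lift and its Hecke action are studied in \cite{To} and \cite{Cav}. Each of these constructions starts from a universal abelian scheme and uses correspondences generated by its endomorphisms and its polarization.

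Let now $F$ be a totally real field of degree $d$, with set of real places $I$, and let $B$ be a quaternion algebra over $F$ whose set $\Sigma\subset I$ of split real places has $r\geq 1$ elements. The Shimura varieties $S_U$ of $B^\times$ are defined over a totally real reflex field $F_\Sigma$, which is $F$ when $r=1$. If $\Sigma\neq I$ they are not of PEL type. The usual remedy, due to Shimura and Deligne \cite[\S 6]{De1}, is to pass to a unitary group, and it produces motives over a CM extension of the reflex field (see \cite{Sa}). Our purpose is to construct the motives over the totally real field itself, using algebraic cycles only.

A \emph{weight} is a pair $(k,w)$, where $k=(k_\tau)_{\tau\in I}$ consists of integers $k_\tau\geq2$, all of the same parity as the integer $w$. It determines a local system $\cL_{k,w}$ on $S_U$. Our first result (Theorem \ref{T:Chow}) extends the main theorem of \cite{MS} to every such $F$, $B$ and $(k,w)$. We obtain a Hecke equivariant relative Chow motive on $S_U/F_\Sigma$ whose Hodge and $\ell$-adic realizations are
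\[
\cL_{k,w}[-rw]\quad\text{($w$ even)},\qquad
\bigl(\cL_{k,w}\oplus\cL_{k,w}\otimes\eta\bigr)[-rw]\quad\text{($w$ odd)}.
\]
Here $\eta$ is the quadratic character of any chosen imaginary quadratic field; it does not affect the Hodge realization.

Our second result (Theorem \ref{T:newforms}) concerns a single Hilbert newform $\pi$ of weight $(k,w)$, of any level and character. Here neither the second copy nor the twist remains. We prove that \emph{there is a Grothendieck motive of rank two over $F$ whose $\lambda$-adic realizations are the Galois representations $\rho_{\pi,\lambda}$}, provided one of the following holds:
\begin{itemize}
\item[(1)] $d$ is odd, or $\pi$ is in the discrete series at some finite place;
\item[(2)] $k_\tau\geq4$ for at least one $\tau$.
\end{itemize}
In case (1) the coefficient field is the Hecke field of $\pi$, the smallest possible one. Case (2) includes forms which occur on no Shimura curve, such as forms of level one over a field of even degree.

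Let us compare with what was known. When some $k_\tau>2$, Blasius and Rogawski \cite{BR} find $\rho_{\pi,\lambda}$ in the endoscopic cohomology of Picard modular surfaces. These surfaces, like the unitary curves of \cite{Sa}, are defined over a CM extension of $F$. Restriction of scalars gives a motive over $F$ of rank four, for the sum of $\rho_{\pi,\lambda}$ and a quadratic twist, and to split it by an algebraic cycle is a case of the Tate conjecture. If absolute Hodge or motivated cycles are allowed, the first result and case (1) of the second follow from the theorems of Deligne and Andr\'e on Hodge classes on abelian varieties (see \cite{Mi}, \cite{And}). To our knowledge, with algebraic cycles the first result is new for $\Sigma\neq I$ and the second for $F\neq\Q$, apart from parallel weight two and CM forms.

The proof has three steps. First, the abelian scheme coming from the unitary group exists only locally for the finite \'etale topology of $S_U$. It is locally unique up to isogeny, however, and complex conjugation preserves its isogeny class. Ancona's theorem, which rests on work of O'Sullivan \cite{OS}, then allows us to glue. Second, when $r=1$ we pass from even to odd weights by tensoring with the abelian scheme that Mumford \cite{Mu} obtains by corestriction. The Dirac operators of \cite{MS} are not known to be algebraic on this product, but Hecke operators can replace them. Third, for case (2) we follow Blasius and Rogawski in using endoscopy, but we use an inner form of $\GSp_4$, whose reflex field is $F$. This last step depends on the multiplicity formula of Chan and Gan \cite{CG} and on the Eichler--Shimura relation in the preprint \cite{DHKZ}.

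One would like to have a single copy at the level of Chow motives in all weights, and a motive for every newform. We do not prove this much, and \S\ref{S:final} explains what is missing.

The plan is the following. In \S2 we recall Ancona's theorem, and in \S3 we introduce the auxiliary Shimura data. The gluing is carried out in \S4, for $B^\times$ and for the inner form of $\GSp_4$ at the same time. The two results above are proved in \S5.

Number fields used as coefficients or as reflex fields are subfields of $\C$. We write $T_M=\operatorname{Res}_{M/\Q}\mathbb{G}_m$, and we follow \cite{De3} for the conventions on Hodge structures. A \emph{Grothendieck motive} is a pure motive for algebraic cycles modulo homological equivalence.

\section{Lefschetz morphisms and descent}

Let $S$ be a smooth quasi-projective scheme over a number field $\kappa\subset\C$, and let $\CHM(S)$ be the category of relative Chow motives over $S$ with coefficients in a number field $L$ (see \cite{DM}). An object of $\cR(S)$ is a variation of Hodge structures on $S(\C)$ with an action of $L$, together with a lisse $L\otimes\Q_\ell$-sheaf on $S$ and a comparison isomorphism for each prime $\ell$. There is a realization functor $R$ from $\CHM(S)$ to graded objects of $\cR(S)$. If $S$ is connected, a morphism in $\cR(S)$ is determined by its value at one complex point. For abelian schemes over $S$ and $L=\Q$, \cite[4.4.3]{De2} and Galois descent give
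\begin{equation}\label{E:hom}
\Hom(A,A')\otimes\Q=\Hom_{\cR(S)}(H_1(A),H_1(A')).
\end{equation}

\begin{lemma}\label{L:descent}
If $f:Y\to S$ is a finite \'etale Galois cover with group $\Delta$, then $f^*$ identifies $\CHM(S)$ with the category of $\Delta$-equivariant objects of $\CHM(Y)$.
\end{lemma}

\begin{proof}
The functor is fully faithful because $\mathrm{CH}(Z)_L=\mathrm{CH}(Z\times_SY)_L^\Delta$. An equivariant object $M$ is the pull-back of the image of $|\Delta|^{-1}\sum_{\delta\in\Delta}\delta$ on $f_*M$.
\end{proof}

Fix $b\geq1$ and consider the motives $h^1(A)^{\otimes b}$, for variable abelian schemes $A/S$. A morphism between them is called \emph{Lefschetz} if it is an $L$-linear combination of composites of morphisms of three kinds: permutations of the factors, tensor products of homomorphisms, and the projectors onto $L(-1)\otimes h^1(A)^{\otimes(b-2)}$ defined by polarizations. It is \emph{locally Lefschetz} if it becomes Lefschetz on a finite \'etale cover. For $S$ connected and $y\in S(\C)$, let $\Lef(A)$ be the algebraic group of automorphisms of $H_1(A_y,\Q)$ which commute with $\operatorname{End}_S(A)$ and preserve the form given by a polarization.

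\begin{theorem}[Ancona]\label{T:Ancona}
Suppose that $S$ is connected and let $y\in S(\C)$.
\begin{itemize}
\item[(1)] A locally Lefschetz morphism is determined by its realization at $y$.
\item[(2)] A linear map $H^1(A_y,L)^{\otimes b}\to H^1(A'_y,L)^{\otimes b}$ which commutes with $\Lef(A\times A')$ is the realization of a Lefschetz morphism.
\end{itemize}
\end{theorem}

\begin{proof}
For one abelian scheme $A$, \cite[Th\'eor\`eme 6.1]{An} states that the algebra generated by the endomorphisms of $h^1(A)^{\otimes b}$ of the three kinds above maps isomorphically onto the commutant of $\Lef(A)$. Apply this to the product of the finitely many abelian schemes involved. For (1), first pass to a connected Galois cover, using Lemma \ref{L:descent}.
\end{proof}

\section{Unitary groups attached to a quaternion algebra}

\subsection{The quaternionic Shimura data}

Let $F$, $B$, $\Sigma$ and $r$ be as in the introduction, and fix $B_\tau\simeq M_2(\R)$ for $\tau\in\Sigma$. Let $n\in\{1,2\}$. We give $M_n(B)$ the involution $x^*={}^tx^\iota$, where $\iota$ is the main involution, and we consider the $\Q$-group
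\[
G=\{g\in M_n(B)^\times:g^*g\in F^\times\}.
\]
It is an inner form of $\operatorname{Res}_{F/\Q}\GSp_{2n}$ with center $T_F$, and it equals $B^\times$ when $n=1$. Let $h(\alpha+i\beta)\in G(\R)$ be the scalar matrix with entry $\left(\begin{smallmatrix}\alpha&\beta\\-\beta&\alpha\end{smallmatrix}\right)$ at the places of $\Sigma$, and $1$ at the other real places. The involution $x\mapsto h(i)^{-1}x^*h(i)$ is positive. The conjugacy class $X$ of $h$ gives a Shimura datum $(G,X)$ of abelian type. Its reflex field $F_\Sigma$ is the fixed field of the stabilizer of $\Sigma$ in $\operatorname{Aut}(\C)$. For a neat open compact subgroup $U\subset G(\A_f)$ we write $S_U$ for the canonical model over $F_\Sigma$.

Let $V$ be an $L$-linear representation of $G$ on which $T_F$ acts by $N_{F/\Q}^{-w}$. It defines an object $\cL(V)\in\cR(S_U)$ of weight $rw$, whose underlying local system is $G(\Q)\backslash(V\times X\times G(\A_f))/U$. When $g^{-1}U'g\subset U$ there is a finite \'etale map $[g]:S_{U'}\to S_U$, and $[g]^*\cL(V)=\cL(V)$. An \emph{equivariant motive} is a family $M_U\in\CHM(S_U)$ with transitive isomorphisms $[g]^*M_U\simeq M_{U'}$, equal to the identity when $U'=U$ and $g\in U$. Realizations of equivariant motives are always identified compatibly with these isomorphisms.

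The field $F_\Sigma$ is real. By the theorem of Milne and Shih \cite{MSh}, complex conjugation acts on $S_U(\C)$ by
\begin{equation}\label{E:conj}
[x,g]\mapsto[\bar x,g],\qquad\text{where }\bar x(z)=x(\bar z).
\end{equation}
As this holds at all levels, the induced map on the stalks of the $\ell$-adic sheaves $\cL(V)_\ell$ is $[v,x,g]\mapsto[v,\bar x,g]$.

\subsection{The unitary Shimura data}

Fix an imaginary quadratic field $K\subset\C$. Put $E=F\otimes K$ and $D=M_n(B)\otimes_\Q K$, and extend $*$ to $D$ by the conjugation of $K$. We define three connected reductive groups over $\Q$:
\begin{align*}
H&=\{g\in D^\times:g^*g\in F^\times\},\\
\tG&=\{(g,t)\in H\times T_K:g^*g=t\bar t\},\\
P&=(H\times T_K)/\{(z,N_{E/K}(z)^{-1}):z\in T_E\}.
\end{align*}
Let $\nu(g,t)=t\bar t$ and $\tG^1=\ker\nu\subset\tG$. We write $[g,t]$ for the class of $(g,t)$ in $P$. By Hilbert's Theorem 90, $H(\Q)\times K^\times\to P(\Q)$ is surjective. There are homomorphisms
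\[
G\to P,\quad g\mapsto[g,1],\qquad\qquad q:\tG\to P,\quad(g,t)\mapsto[g,t^{r-d}],
\]
and $q$ induces an isomorphism of adjoint groups.

Let $h_E(z)\in T_E(\R)=\prod_\tau\C^\times$ have component $1$ on $\Sigma$ and $z$ elsewhere. For $x\in X$ put
\[
\tilde x(z)=(x(z)h_E(z),z)\in\tG(\R).
\]
Since $N_{E/K}h_E(z)=z^{d-r}$, we have $q\circ\tilde x=[x,1]$. We thus obtain morphisms of Shimura data
\[
(G,X)\longrightarrow(P,X_P)\longleftarrow(\tG,\widetilde X),
\]
and the three reflex fields are contained in $F_\Sigma K$.

\begin{lemma}\label{L:polarization}
Let $(Q,*)$ be a semisimple $\Q$-algebra with involution. Let $J\in Q_\R$ satisfy $J^*=J^{-1}=-J$, and suppose that $x\mapsto J^{-1}x^*J$ is positive. There is an alternating form $\psi$ on $Q$ such that $\psi(x,Jx)>0$ for $x\neq0$ and $\psi(gx,y)=\psi(x,g^*y)$ for $g\in Q$.
\end{lemma}

\begin{proof}
Take $\psi(x,y)=\Tr_{Q/\Q}(\delta x^*y)$, where $\delta=-\delta^*\in Q$ is close to $J^{-1}$.
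\end{proof}

The group $\tG$ acts faithfully on the algebra $\Lambda=D\times K$ by left multiplication. The lemma, with $J=\tilde h(i)$, gives a form $\psi$ on $\Lambda$ and an embedding of $(\tG,\widetilde X)$ in the Siegel datum of $(\Lambda,\psi)$. At small level, the Shimura variety of $\tG$ therefore carries an abelian scheme $A$ with $H_1(A)=\cL(\Lambda)$, and the Weil pairing gives $\cL(\nu)\simeq\Q(1)$. We note that
\begin{equation}\label{E:commutant}
\tG^1=\{\text{automorphisms of }(\Lambda,\psi)\text{ which commute with the right multiplications}\}.
\end{equation}

Let $\theta$ denote the automorphisms of $\Lambda$, $\tG$ and $P$ induced by the conjugation of $K$ and the identity of $M_n(B)$. The image of $G$ in $P$ is fixed by $\theta$. We let $u\in H(\Q)$ act on $\Lambda$ by left multiplication by $(u,1)$.

\begin{remark}\label{R:frame}
Suppose that $u\in H(\Q)$ and $\gamma=[u,t]\in P(\Q)$, or that $u=\gamma=\theta$. Then $u$ normalizes $\tG^1$, and $q(ugu^{-1})=\gamma q(g)\gamma^{-1}$. Hence, if $\varphi$ is a $\tG^1$-equivariant map from a tensor space of $\Lambda$ to a representation of $P\rtimes\langle\theta\rangle$, so is $\gamma\varphi u^{-1}$.
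\end{remark}

\section{Motives for the representations of the unitary group}

In this section $V$ is an $L$-linear representation of $P\rtimes\langle\theta\rangle$ on which $\mathbb{G}_m\subset T_K$ acts by $t\mapsto t^{-w}$. The eigenspaces $V^\pm$ of $\theta$ are representations of $G$. Writing $\eta$ for the quadratic character of $F_\Sigma K/F_\Sigma$, we put
\[
\cL^\theta(V)=\cL(V^+)\oplus\cL(V^-)\otimes\eta\in\cR(S_U).
\]
Over $F_\Sigma K$ this is $\cL(V)$. By \eqref{E:conj}, complex conjugation acts on it by
\begin{equation}\label{E:conjV}
[v,x,g]\mapsto[\theta v,\bar x,g].
\end{equation}

\subsection{Preliminary lemmas}

Let $\tG$ act on $V$ through $q$. As $\Lambda$ is faithful and $\Lambda\simeq\Lambda^\vee\otimes\nu$, every irreducible constituent of $V$ occurs in some $(\Lambda_L^\vee)^{\otimes b}\otimes\nu^j$. The action of the scalars shows that $b-2j=rw$, and we are free to replace $(b,j)$ by $(b+2,j+1)$. We may therefore fix $m,b\geq1$ and $j$ such that $V$ is a $\tG$-direct summand of $T\otimes\nu^j$, where $T=((\Lambda_L^\vee)^{\oplus m})^{\otimes b}$.

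\begin{definition}\label{D:chart}
A chart on a finite \'etale $S_U$-scheme $Y$ consists of an abelian scheme $A/Y$, a Lefschetz idempotent $e$ of $h^1(A^m)^{\otimes b}$, and an isomorphism
\[
\alpha:R(M)\xrightarrow{\sim}\cL^\theta(V)_Y[-rw],\qquad M=\operatorname{Im}(e)(j),
\]
subject to the following condition. Let $X^+$ be a component of $X$, let $g\in G(\A_f)$, and let $X^+\to Y(\C)$ be any lift of $x\mapsto[x,g]$. Then there is a trivialization $H_1(A)|_{X^+}\simeq\Lambda$ in which
\begin{itemize}
\item[(a)] the Hodge structure at $x$ is $\tilde x$;
\item[(b)] the maps $e:T\to T$ and $\alpha e:T\to V$ are $\tG^1$-equivariant.
\end{itemize}
\end{definition}

Here $Y$ is regarded as a scheme over $F_\Sigma$, and $\cL^\theta(V)$ is trivialized on $X^+$ by $v\mapsto[v,x,g]$. The pull-back of a chart by a morphism of finite \'etale $S_U$-schemes, or by a map $[g]$, is again a chart. If $U'\subset U$, a chart over $S_{U'}$ is also a chart over $S_U$.

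\begin{lemma}\label{L:existence}
There is a chart on some surjective finite \'etale $Y\to S_U$.
\end{lemma}

\begin{proof}
After shrinking $U$, we may assume that it maps into a neat open compact subgroup $U_P\subset P(\A_f)$. For $p\in P(\A_f)$ and $\widetilde U$ small enough, the map
\[
\Sh_{\widetilde U}(\tG)\to\Sh_{U_P}(P),\qquad[x',g']\mapsto[q\circ x',q(g')p],
\]
is defined over $F_\Sigma K$. It is finite \'etale because $q$ is an isomorphism on adjoint groups. By real approximation $P(\A_f)$ acts transitively on the components of $\Sh(P)$, so finitely many of these maps cover $\Sh_{U_P}(P)$. Let $Y$ be the pull-back of their disjoint union to $S_U\otimes F_\Sigma K$, and let $A/Y$ be the pull-back of the abelian scheme of \S3.

We first regard $Y$ as a scheme over $F_\Sigma K$. The pull-backs of $\cL(V)$ from $S_U$ and from $\Sh(\tG)$ agree, since both come from $\Sh(P)$. By \eqref{E:hom} the right multiplications on $\Lambda$ are endomorphisms of $A$ up to isogeny. Thus $\Lef(A^m)\subset\tG^1$ on each connected component of $Y$, by \eqref{E:commutant}. Theorem \ref{T:Ancona} lifts the projector of $T\otimes\nu^j$ onto $V$ to a Lefschetz idempotent $e$. This gives $M$, and an isomorphism $\alpha$ over $F_\Sigma K$.

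As a scheme over $F_\Sigma$, $Y$ has complex points $Y_1\sqcup\overline{Y}_1$, where $Y_1$ is the set of complex points over $F_\Sigma K$. The $\ell$-adic components of $\alpha$ are defined on the scheme $Y$, and on $Y_1$ they come from an isomorphism of variations of Hodge structures. On $R(M)$, complex conjugation preserves the rational structure and exchanges the Hodge types $(p,p')$ and $(p',p)$. By \eqref{E:conjV} it does the same on $\cL^\theta(V)$. Therefore the $\ell$-adic components of $\alpha$ come from an isomorphism of variations on $\overline{Y}_1$ as well. It remains to check (a) and (b).

Suppose that the lift takes values in $Y_1$. Its composite with the map to $\Sh_{\widetilde U}(\tG)$ has the form $x\mapsto[x',g']$, with $x'$ depending continuously on $x$. In the corresponding trivialization of $H_1(A)$ the Hodge structure is $x'$, and $e$ is the projector $\mathrm{pr}$ onto $V$. There is $\gamma=[u,t]\in P(\Q)$, independent of $x$, which carries $(q\circ x',q(g')pU_P)$ to the image of $(x,g)$. Then $\alpha e=\gamma\circ\mathrm{pr}$, up to a scalar coming from the Tate twist. The homomorphisms $ux'u^{-1}$ and $\tilde x$ agree in the adjoint group of $\tG$ and in its maximal abelian quotient, so they are equal. Composing the trivialization with $u$ gives (a), and (b) follows from Remark \ref{R:frame}.

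Suppose now that the lift takes values in $\overline{Y}_1$. Choose a trivialization for the conjugate lift, with associated map $\varphi:T\to V$, and transport it by complex conjugation. The Hodge structure at $x$ is then
\[
z\mapsto(x(z)h_E(\bar z),\bar z)=\theta\,\tilde x(z)\,\theta^{-1},
\]
and $\alpha e=\pm\theta\varphi$ by \eqref{E:conjV}. Composing the trivialization with $\theta$ gives (a). It turns $\alpha e$ into $\pm\theta\varphi\theta^{-1}$, so Remark \ref{R:frame} gives (b).
\end{proof}

\begin{lemma}\label{L:uniqueness}
Given two charts $(A_i,e_i,\alpha_i)$ on $Y$, there is a unique locally Lefschetz morphism $M_1\to M_2$ with realization $\alpha_2^{-1}\alpha_1$. These morphisms are isomorphisms, and they are compatible with composition and pull-back.
\end{lemma}

\begin{proof}
By Theorem \ref{T:Ancona}(1) it suffices to prove existence. We may suppose that $Y$ is connected. Choose a lift $X^+\to Y(\C)$, which is the universal cover of a component $Z$ of $Y(\C)$, and choose trivializations for the two charts. By (a), the following are morphisms of variations of Hodge structures on $X^+$: the identity of $\Lambda$, from $H_1(A_1)$ to $H_1(A_2)$; the right multiplications on $H_1(A_1)$; and the map $H_1(A_1)\to H_1(A_1^\vee)$ given by $\psi$.

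Consider a polarized integral variation of weight zero on $Z$. Its integral horizontal sections on $X^+$ which are everywhere of type $(0,0)$ form a lattice with a positive definite form. The group $\pi_1(Z)$ preserves both, and so acts through a finite quotient. Hence the above morphisms descend to a finite \'etale cover of $Z$. There, by \cite[4.4.3]{De2}, they are homomorphisms of abelian schemes up to isogeny. The cover and the homomorphisms are defined over a number field, so the homomorphisms exist on a connected Galois cover $Y'\to Y$.

Over $Y'$, \eqref{E:commutant} shows that $\Lef(A_1^m\times A_2^m)$ is contained in $\tG^1$, acting diagonally. By (b) it commutes with $\alpha_2^{-1}\alpha_1e_1$. Theorem \ref{T:Ancona}(2) gives a Lefschetz morphism over $Y'$ which has this realization at one point, and therefore everywhere. Since this realization is defined on $Y$, the morphism is Galois invariant by Theorem \ref{T:Ancona}(1). It descends to $Y$ by Lemma \ref{L:descent}.
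\end{proof}

\subsection{The motives}

\begin{theorem}\label{T:glue}
There is an equivariant motive $M(V)$ over $F_\Sigma$, with coefficients in $L$, such that
\[
R(M(V))=\cL^\theta(V)[-rw].
\]
If $V$ is only a representation of $P$, there is an equivariant motive over $F_\Sigma K$ with realization $\cL(V)[-rw]$.
\end{theorem}

\begin{proof}
Over each connected component of $S_U$, Lemma \ref{L:existence} gives a chart on a Galois cover, with group $\Delta$ say. For $\delta\in\Delta$ its pull-back by $\delta$ is another chart. Lemma \ref{L:uniqueness} gives isomorphisms $\delta^*M\simeq M$ which satisfy the cocycle condition. Under $\alpha$ they realize the descent datum of $\cL^\theta(V)$. By Lemma \ref{L:descent}, $M$ descends to a motive $M(V)_U$ with the required realization.

Comparing two charts on a common cover, we see from Lemma \ref{L:uniqueness} that $M(V)_U$ is independent of the chart, up to a transitive system of isomorphisms. Since $[g]^*M(V)_U$ is obtained from a chart over $S_{U'}$, these isomorphisms make the family equivariant. The last assertion is proved in the same way over $F_\Sigma K$, where $\overline{Y}_1$ and $\theta$ do not appear.
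\end{proof}

\begin{remark}\label{R:split}
When $\Sigma=I$ the field $K$ is not needed. Take $H=G$, $\Lambda=M_n(B)$, $\tG=\{g\in G:g^*g\in\mathbb{G}_m\}$, $P=G/\ker(N_{F/\Q}:T_F\to\mathbb{G}_m)$ and $\tilde x=x$. All reflex fields are $\Q$. The same proof, without $\overline{Y}_1$ and $\theta$, gives an equivariant motive over $\Q$ with realization $\cL(V)[-rw]$. On the Shimura variety of $\tG$ this is the motive of \cite{An}.
\end{remark}

\section{Realizations}

Let $V_\tau$ be the standard representation of the factor $\GSp_{2n}$ of $G_\C$ indexed by $\tau$. Given integers $a_\tau\geq0$ of the same parity as $w$, let $V(a,w)$ be the irreducible representation of $G_\C$ with central character $N_{F/\Q}^{-w}$ whose restriction to the derived group is $\bigotimes_\tau\Sym^{a_\tau}V_\tau$. Let $\Q(a)$ be the fixed field of the stabilizer of $a=(a_\tau)$ in $\operatorname{Aut}(\C)$.

The Lie algebra $\mathfrak p$ of the adjoint group of $P$ is an $F$-vector space, and $P\rtimes\langle\theta\rangle$ acts on it $F$-linearly. Put $m_\tau=\lfloor a_\tau/2\rfloor$. Let $W_a$ be the subspace of $\Sym^{\sum m_\tau}_\Q(\mathfrak p)\otimes\Q(a)$ on which the homotheties by $F^\times$ act through $\prod_\tau\tau^{m_\tau}$. Then $W_{a,\C}=\bigotimes_\tau\Sym^{m_\tau}\mathfrak p_\tau$, where $\mathfrak p_\tau=\mathfrak{sl}_{2n}$. The $+1$-eigenspace of $\theta$ on $\mathfrak p_\tau$ is $\Sym^2V_\tau$ and the $-1$-eigenspace is the primitive part of $\wedge^2V_\tau$. Looking at highest weights, we find that
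\begin{equation}\label{E:mult}
V((2m_\tau),0)\text{ occurs exactly once in }W_{a,\C},\text{ and }\theta\text{ acts trivially on it.}
\end{equation}

\subsection{Chow motives of quaternionic modular forms}

Here $n=1$, so that $G=B^\times$. The local system of the introduction is $\cL_{k,w}=\cL(V(k-2,w))$. When $w$ is even, \eqref{E:mult} shows that $V(k-2,w)$ is defined over $\Q(k)$, which is $\Q$ for parallel weights.

\begin{theorem}\label{T:Chow}
Let $B$ be a quaternion algebra over a totally real field $F$, split at $r\geq1$ real places. Let $V$ be an $L$-linear algebraic representation of $B^\times$ on which $F^\times$ acts by $N_{F/\Q}^{-w}$.
\begin{itemize}
\item[(1)] Suppose that $w$ is even or that $\Sigma=I$. There is an equivariant Chow motive $M_U\in\CHM(S_U)$ over $F_\Sigma$, with coefficients in $L$, such that
\[
R(M_U)=\cL(V)[-rw].
\]
\item[(2)] Suppose that $w$ is odd, and let $K$ be any imaginary quadratic field. There is such a motive with
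\[
R(M_U)=\bigl(\cL(V)\oplus\cL(V)\otimes\eta\bigr)[-rw].
\]
If $K\subset L$, there is also an equivariant Chow motive over $F_\Sigma K$ with realization $\cL(V)[-rw]$.
\end{itemize}
\end{theorem}

\begin{proof}
For $n=1$ we have $H=G\cdot T_E$, both groups being connected of dimension $5d$. Hence
\[
P=(G\times T_K)/\{(z,N_{F/\Q}(z)^{-1}):z\in T_F\},
\]
and $\theta$ acts through $T_K$. If $\chi$ is a representation of $T_K\rtimes\langle\theta\rangle$ on which $\mathbb{G}_m$ acts by $t^{-w}$, then $V\boxtimes\chi$ is a representation of $P\rtimes\langle\theta\rangle$, to which Theorem \ref{T:glue} applies.

For even $w$ take $\chi=N_{K/\Q}^{-w/2}$, with $\theta$ acting trivially. For odd $w$ take $\chi=K\otimes N_{K/\Q}^{-(w+1)/2}$, where $T_K$ acts on the $\Q$-plane $K$ by multiplication and $\theta$ acts by conjugation. The eigenvalues of $\theta$ on $K$ are $1$ and $-1$, which gives the stated realization. If $K\subset L$, apply the last assertion of Theorem \ref{T:glue} with the character $t\mapsto t(t\bar t)^{-(w+1)/2}$ of $T_K$. The case $\Sigma=I$ of (1) is Remark \ref{R:split}.
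\end{proof}

\begin{corollary}\label{C:absolute}
Suppose that $B$ is a division algebra. The direct image of $M_U$ is a Chow motive over $F_\Sigma$ on which the Hecke correspondences act. Its Betti and $\ell$-adic realizations in degree $i$ are $H^{i-rw}(S_U,\cL(V))$ in case (1), and the sum of this group and its twist by $\eta$ in case (2).
\end{corollary}

\begin{proof}
The scheme $S_U$ is projective and $R(M_U)$ lies in a single degree. A double coset acts by pull-back, the equivariance isomorphism and the trace, and this realizes the usual Hecke operator.
\end{proof}

\subsection{Hecke projectors}

From now on $d>1$ and $\Sigma=\{\tau_1\}$, and $n$ is $1$ or $2$. Then $S_U$ is projective, and $\tau_1$ identifies $F$ with $F_\Sigma$. For an irreducible admissible representation $\Pi_f$ of $G(\A_f)$ put
\[
H(\Pi_f,V)=\Hom_{G(\A_f)}\bigl(\Pi_f,\varinjlim\nolimits_UH^*(S_U,\cL(V))\bigr).
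\]

\begin{proposition}\label{P:Hecke}
Let $w\in\{0,1\}$. Suppose that $V(a,w)$ is the only irreducible $V$ for which $H(\Pi_f,V)\neq0$. Then $H(\Pi_f,V(a,w))$ is the realization of a Grothendieck motive over $F$ with coefficients in a number field $L$. If this space has dimension two, with two different Hodge types, we may take for $L$ any number field containing $\Q(a)$ and the field of rationality of $\Pi_f$.
\end{proposition}

\begin{proof}
If $w=0$ put $C=\Q$ and $\mathcal M=M(W_a)$.

If $w=1$ let $C$ be the corestriction of $M_n(B)$ from $F$ to $\Q$, with the involution induced by $*$. It is a central simple algebra, and $C_\C=\operatorname{End}(\bigotimes_\tau V_\tau)$. The group $G$ acts on $C$ by left multiplication, through $g\mapsto\otimes_\tau g_\tau$. Because $r=1$, the image $J$ of $h(i)$ satisfies the hypotheses of Lemma \ref{L:polarization}. We obtain a morphism from $(G,X)$ to a Siegel datum, and so, for small $U$, an abelian scheme $A_C/S_U$ with $H_1(A_C)=\cL(C)$. By \eqref{E:hom}, the motive $h^1(A_C)$ is equivariant and $C$ acts on it through the right multiplications. Put $\mathcal M=M(W_a)\otimes h^1(A_C)$.

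Let $C_0$ be the simple $C_\C$-module. In both cases \eqref{E:mult} and a comparison of highest weights show that, with complex coefficients,
\[
R(\mathcal M)[w]=\bigl(\cL(V(a,w))\oplus\cL'\bigr)\otimes C_0.
\]
Here $\cL'$ is a sum of sheaves $\cL(V')$ and $\cL(V')\otimes\eta$, with $V'$ irreducible and different from $V(a,w)$.

Take $U$ small, so that $\Pi_f^U\neq0$. Let $N$ be the Grothendieck motive over $F$, with coefficients in $L\supset\Q(a)$, given by the direct image of $\mathcal M_U$. The Hecke algebra and $C$ act on $N$. By Matsushima's formula they generate a finite-dimensional semisimple $L$-algebra of endomorphisms. By hypothesis, the $\Pi_f^U$-isotypic part of the realization of $N$ is
\[
\Pi_f^U\otimes C_0\otimes H(\Pi_f,V(a,w)).
\]
If $L$ contains the field of rationality of $\Pi_f$, the central idempotent giving this part is defined over $L$. It cuts out a central simple $L$-algebra $Q$ of degree $\delta=\dim(\Pi_f^U\otimes C_0)$. When $Q$ is split, an idempotent of rank one in $Q$ cuts out the required motive. We can always arrange this by enlarging $L$.

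Under the last hypothesis no enlargement is needed. Complex conjugation exchanges the two Hodge types, and it commutes with $Q$ because $N$ and its endomorphisms are defined over the real field $F$. Its $+1$-eigenspace on the Betti realization of the isotypic part is then a $Q$-module of dimension $\delta$ over $L$. So $Q$ is split.
\end{proof}

\subsection{Yoshida lifts}

We regard a Hilbert newform of weight $(k,w)$ as a cuspidal representation $\pi=\pi^0\otimes|\det|^{w/2}$ of $\GL_2(\A_F)$, where $\pi^0$ has a central character of finite order and $\pi^0_\tau$ is the discrete series of weight $k_\tau$. Its Hecke field is the field of rationality of $\pi_f$, and it contains $\Q(k)$. Let $\rho_{\pi,\lambda}$ be the associated Galois representations \cite{Ca,Ta1,BR}. Their usual normalizations differ by duals and Tate twists, which do not affect the existence of a motive.

In this subsection $n=2$. Let $\pi$ and $\pi'$ be newforms of weights $(k,w)$ and $(k',w)$ with the same central character, and suppose that $|k_\tau-k'_\tau|=2$ for all $\tau$. At a place $u$ of $F$, consider the packet of representations of $G_u$ whose parameter is the sum of those of $\pi_u$ and $\pi'_u$. Its members $\Pi_u^\epsilon$ are indexed by signs. The representation $\Pi_u^\epsilon$ is the theta lift of the Jacquet--Langlands transfers of $\pi_u$ and $\pi'_u$ to the quaternion algebras of invariants $\epsilon$ and $\epsilon\cdot\operatorname{inv}(B_u)$ respectively. The packets are as follows.
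\begin{itemize}
\item If $u$ is finite, $\epsilon$ runs over the signs for which both transfers exist.
\item If $u=\tau_1$, then $\Pi_u^+$ is the generic and $\Pi_u^-$ the holomorphic discrete series.
\item If $u$ is another real place, $G_u$ is compact modulo its center and the packet has one member. The form of smaller weight is the one transferred to the division algebra, so $\epsilon=-1$ exactly when $k_u<k'_u$.
\end{itemize}
The archimedean members are cohomological for $V(a,w)$, where $a_\tau=\min(k_\tau,k'_\tau)-2$. We use two results from the literature.

\begin{theorem}[{Chan--Gan \cite[\S\S2--3]{CG}}]\label{T:CG}
The discrete automorphic representations of $G$ which belong to these packets at almost all places are the representations $\bigotimes_u\Pi_u^{\epsilon_u}$ with $\prod_u\epsilon_u=1$. Each occurs with multiplicity one.
\end{theorem}

\begin{theorem}[{Daniels--van Hoften--Kim--Zhang \cite[\S1.4]{DHKZ}}]\label{T:ES}
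Consider a Shimura variety of abelian type whose group has connected center, of level $U_pU^p$ with $U_p$ hyperspecial and $U^p$ sufficiently small. Let $\ell\neq p$. On its \'etale cohomology with coefficients in a $\mathbb{Z}/\ell^s$-algebra containing $\sqrt p$, the Frobenius at a place of the reflex field above $p$ is annihilated by the Hecke polynomial.
\end{theorem}

\begin{proposition}\label{P:Galois}
Suppose that $\pi'$ has complex multiplication and $\pi$ does not. Let $\Pi=\bigotimes_u\Pi_u^{\epsilon_u}$ be automorphic, with $\epsilon_{\tau_1}=1$. Then $H(\Pi_f,V)=0$ for every irreducible $V\neq V(a,w)$, and the Galois representation on $H(\Pi_f,V(a,w))$ is $\rho_{\pi,\lambda}$, in a normalization independent of $\lambda$.
\end{proposition}

\begin{proof}
By Theorem \ref{T:CG}, $\Pi$ is the only automorphic representation with finite part $\Pi_f$, and it has multiplicity one. Matsushima's formula gives the first assertion. It also identifies $\sigma=H(\Pi_f,V(a,w))$ with the relative Lie algebra cohomology of the generic discrete series. So $\sigma$ has dimension two and lies in degree $3$. Up to a Tate twist its Hodge types are $(a_{\tau_1}+2,1)$ and $(1,a_{\tau_1}+2)$; see \cite{Fa1} and \cite[\S1]{Ta2}.

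Fix $\iota:\overline\Q_\ell\simeq\C$ inducing $\lambda$, and replace $\sigma$ by its semisimplification. This is harmless, since the result will be irreducible. Let $U=U_pU^p$ with $U_p$ hyperspecial, and let $\Phi$ be the value of the Hecke polynomial at Frobenius. The reduction modulo $\ell^s$ of a lattice in $\cL(V(a,w))$ becomes constant on the tower obtained by shrinking $U^p$. By Theorem \ref{T:ES}, $\Phi$ kills the $E_2$-terms of the Hochschild--Serre spectral sequence of this tower. Hence $\Phi^4$ kills $H^3$ for every $s$, and so $\Phi$ is nilpotent on $\sigma$.

At a prime of $F$ of degree one, the Hecke polynomial is attached to the four-dimensional representation of the dual group $\GSp_4$. On $\Pi_f$ it is therefore the characteristic polynomial of Frobenius on $\rho\oplus\rho'$, where $\rho$ and $\rho'$ are the representations of $\pi$ and $\pi'$ in a fixed common normalization. Let $\cG$ be the Zariski closure of the image of the Galois group in $\GL(\sigma)\times\GL(\rho)\times\GL(\rho')$. It is reductive, and by Chebotarev's theorem
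\begin{equation}\label{E:eigen}
\text{for all }g\in\cG,\text{ every eigenvalue of }\sigma(g)\text{ is an eigenvalue of }\rho(g)\text{ or of }\rho'(g).
\end{equation}

Let $\cG'$ be the derived group of $\cG^0$. It acts trivially on $\rho'$. The representation $\rho$ is irreducible \cite{Ta1}, is not induced, and has distinct Hodge--Tate weights, so $\rho(\cG')=\SL_2$. By \eqref{E:eigen}, each weight of a maximal torus of $\cG^0$ on $\sigma$ is a weight of $\rho$ or of $\rho'$.

We now assume that
\begin{equation}\label{E:order}
k'_{\tau_1}=k_{\tau_1}+2;
\end{equation}
this ordering at $\tau_1$ is part of the hypothesis of the proposition, and it will hold in the application. By the Hodge--Tate comparison theorem \cite{Fa2}, applied to the motive of Proposition \ref{P:Hecke}, the two Hodge--Tate weights of $\sigma$ at $\iota^{-1}\tau_1$ differ by $a_{\tau_1}+1=k_{\tau_1}-1$. Those of $\rho'$ differ by $k_{\tau_1}+1$. Evaluating on the Hodge--Tate cocharacter, we see that the two weights of $\sigma$ cannot both be weights of $\rho'$. So one of them is a weight of $\rho$, and the action of the Weyl group shows that $\sigma$ and $\rho$ have the same weights. Their restrictions to $\cG^0$ are thus isomorphic and irreducible. Hence $\sigma\simeq\rho\otimes\xi$ for a character $\xi$ of $\cG/\cG^0$.

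Let $g\in\cG$. Multiplying $g$ by an element of $\cG'$ does not change $\xi(g)$, $\rho'(g)$ or $c=\det\rho(g)$, and it allows us to give $\rho(g)$ the eigenvalues $x$ and $c/x$ for any $x\neq0$. For general $x$, the number $\xi(g)x$ is neither $c/x$ nor an eigenvalue of $\rho'(g)$. By \eqref{E:eigen} it equals $x$. Therefore $\xi=1$.
\end{proof}

\subsection{Grothendieck motives of Hilbert newforms}

\begin{theorem}\label{T:newforms}
Let $\pi$ be a Hilbert newform of weight $(k,w)$ over a totally real field $F$. Suppose that one of the following holds:
\begin{itemize}
\item[(1)] $[F:\Q]$ is odd, or $\pi_v$ is in the discrete series for some finite place $v$;
\item[(2)] $k_\tau\geq4$ for some $\tau$.
\end{itemize}
Then there is a Grothendieck motive over $F$, of rank two over a number field $L$, whose $\lambda$-adic realization is $\rho_{\pi,\lambda}$ for every finite place $\lambda$ of $L$. In case (1) we may take $L$ to be the Hecke field of $\pi$.
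\end{theorem}

\begin{proof}
For $F=\Q$ this is known \cite{Sc}, so let $d>1$. After a Tate twist we may assume that $w\in\{0,1\}$.

(1) Choose $B$ split at exactly one real place, ramified at $v$ if $d$ is even, and split at all other finite places. Let $n=1$ and $a=k-2$, and let $\Pi$ be the Jacquet--Langlands transfer of $\pi$ to $B^\times$. By strong multiplicity one and Matsushima's formula, all the hypotheses of Proposition \ref{P:Hecke} hold, and the field of rationality of $\Pi_f$ is the Hecke field. The Galois representation on $H(\Pi_f,V(a,w))$ is $\rho_{\pi,\lambda}$ by \cite{Ca}.

(2) Suppose first that $\pi$ has complex multiplication, so that $\rho_{\pi,\lambda}$ is induced from an algebraic Hecke character of a CM field $E'$. The infinity type of this character is an integral combination of CM types. By Casselman's theorem (see \cite[Ch.~I, \S4]{Sch}), and after enlarging the coefficients, the character is realized by a tensor product of an Artin motive, of summands of motives $h^1$ of CM abelian varieties over $E'$, and of their duals. The direct image of this motive over $F$ is the one we want.

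By (1) we may now suppose that $d$ is even, that $\pi$ is in the discrete series at no finite place, and that it has no complex multiplication. Choose $\tau_2$ with $k_{\tau_2}\geq4$, a real place $\tau_1\neq\tau_2$, and a finite place $v$. Let $B$ be ramified exactly at $v$ and at the $d-1$ real places other than $\tau_1$, and let $n=2$. Put
\[
k'_{\tau_2}=k_{\tau_2}-2,\qquad k'_\tau=k_\tau+2\quad(\tau\neq\tau_2).
\]

We claim that there is a CM newform $\pi'$ of weight $(k',w)$, supercuspidal at $v$, with the same central character as $\pi$. Let $\omega$ be the central character of $\pi^0$. Let $E'/F$ be a CM quadratic extension in which $v$ is inert, and let $\eta'$ be its quadratic character. Extend $\omega_v\eta'_v$ to a character $\chi_v$ of $E_v'^\times$ which is not conjugation invariant. This is possible because only finitely many of the infinitely many extensions are invariant. Put $\chi_\tau(z)=(z/|z|)^{k'_\tau-1}$. The characters $\omega\eta'$, $\chi_v$ and $\chi_\tau$ agree on the overlaps of their domains, so they define a character of $\A_F^\times E_v'^\times E_\infty'^\times$. This group meets $E'^\times$ in $F^\times$, and its image in the id\`ele class group of $E'$ is closed. The character therefore extends to a Hecke character $\chi$ of $E'$. The automorphic induction of $\chi$, twisted by $|\det|^{w/2}$, is the required $\pi'$.

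Consider the packets attached to $\pi$ and $\pi'$. At every finite place the packet has one member, of sign $+1$; at $v$ it is non-empty because $\pi'_v$ is supercuspidal. At $\tau_2$ the sign is $+1$. At the $d-2$ real places other than $\tau_1$ and $\tau_2$ it is $-1$. Since $d$ is even, Theorem \ref{T:CG} shows that the member with $\epsilon_{\tau_1}=1$ is automorphic. Condition \eqref{E:order} holds, and Propositions \ref{P:Hecke} and \ref{P:Galois} give the motive.
\end{proof}

\subsection{Final remarks}\label{S:final}

The Chow motive of Theorem \ref{T:Chow}(2) contains a twisted second copy, which we cannot remove in general when $\Sigma\neq I$. The two corresponding representations of $P$ differ by the character $[g,t]\mapsto t/\bar t$, where $g\in G$. This character is trivial on $G$ but not on $\tG^1$. It therefore gives Hodge classes of Weil type which are not generated by divisors. Their algebraicity is open in general; see \cite{Ma} for results in small dimension.

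Theorem \ref{T:newforms} leaves out the forms of parallel weight $2$ or $3$, over fields of even degree, which are in the discrete series at no finite place. The proof needs an auxiliary form of the same parity whose weight is smaller at one place, and in these two cases there is no such cohomological weight. In parallel weight $2$ the question is that of the existence of the abelian variety attached to the form, for which see \cite{Bl}. Finally, we do not lift the Hecke projectors to rational equivalence, nor do we compare the motives obtained from different quaternion algebras.

\end{document}
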